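\documentclass[10pt,oneside,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath, amsthm, amssymb, slashed}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cone}{\mathbf{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\osc}{osc}
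\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Generic singularities of $\Z_2$ harmonic one-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A divergent sequence of flat $\SL_2(\C)$ connections on a closed three-manifold gives rise to an action of the fundamental group on a tree and, for every metric, to a $\Z_2$ harmonic one-form. We prove that for an open and dense set of metrics the branch set of this form obeys Plateau's laws: it is a finite graph whose edges are smooth and meet in fours at the tetrahedral angle. If the tree is trivalent, it is a smooth link. The result applies also to the Seiberg--Witten monopoles with two spinors which come from flat $\SL_2(\R)$ connections. The proof combines \emph{a priori} estimates for differences of harmonic maps into trees with a bound on the multiplicity of a twisted ground state.
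\end{abstract}
\maketitle

\section{Introduction}

$\Z_2$ harmonic one-forms and spinors describe how solutions of gauge-theoretic equations on a three-manifold escape to infinity. Taubes found them as limits of flat $\SL_2(\C)$ connections \cite{taubes1}, and Haydys and Walpuski as limits of Seiberg--Witten monopoles with multiple spinors \cite{hw}. In both theories the convergence takes place away from a closed set $Z$, and little can be done with the limit until the structure of $Z$ is known. In this article we determine $Z$ for a generic metric in the first theory, and in the part of the second which overlaps with it.

Let $Y$ be a closed, connected, oriented three-manifold with a smooth metric $g$. A \emph{$\Z_2$ harmonic one-form} consists of a closed set $Z \neq Y$, a flat Euclidean line bundle $\ell \to Y \setminus Z$, and an $\ell$-valued one-form $v$ satisfying
\[ dv = 0, \qquad d^* v = 0, \qquad \nabla v \in L^2, \]
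such that $|v|$ extends to a H\"older continuous function on $Y$ with zero set $Z$.

For Seiberg--Witten monopoles on a circle times a surface, Doan proved that $Z$ is a union of circles. He put first on his list of open problems the question whether $Z$ is a smooth curve in general \cite{doan}. It is known to be rectifiable and of finite length \cite{taubes2, zhang}. For special metrics it can be complicated: Chen and He constructed examples on $\R^3$ with a Cantor set of irregular points, and examples on a ball which branch along any graph with even valences \cite{ch2}. The deformation and gluing theories \cite{donaldson, parker} assume that the branch set is a smooth link along which the solution vanishes to order $1/2$, in the expectation that this is the generic situation.

The forms we consider are obtained as follows. Let $\pi_1(Y)$ act by isometries on a complete $\R$-tree $T$, fixing no point and no end. For every $g$ there is an equivariant harmonic map $u \colon \widetilde Y \to T$ \cite{ks2}, and $v = du$ is a $\Z_2$ harmonic one-form. He, Wentworth, and Zhang showed that the limits in Taubes' theorem are differentials of harmonic maps into trees \cite{hwz}. Let $\cM$ be the set of metrics for which the line bundle $\ell$ of such a map is non-trivial. For the remaining metrics $v$ is an ordinary smooth harmonic form; there are none if $b_1(Y) = 0$. We will see that $\cM$ is open in the $C^\infty$ topology and that $u = u_g$ is unique for $g \in \cM$.

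Two homogeneous two-valued harmonic functions $\phi$ on $\R^3$ appear in the answer. The \emph{triple cone} is $\phi = \re z^{3/2}$ on $\C \times \R$. For the \emph{tetrahedral cone} of Taubes and Wu \cite{tw}, divide $\R^3$ into the four cones over the faces of a regular tetrahedron. In one of them take the positive homogeneous harmonic function vanishing on the boundary, and continue it by odd reflection. We say that $v$ is \emph{modelled on} $\phi$ at $x$ if its rescalings about $x$, suitably normalised, converge to $d\phi$ in some orthonormal coordinates.

\begin{thm}\label{thm:main}
There is an open and dense subset $\cR \subset \cM$ such that for $g \in \cR$ every point $x \in Z$ is of one of the following types.
\begin{enumerate}
\item Near $x$ the form $v$ is smooth and single-valued, and $\nabla v(x)$ is invertible.
\item The form $v$ is modelled on the triple cone, and $Z$ is a smooth curve near $x$.
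\item The form $v$ is modelled on the tetrahedral cone. Near $x$ the set $Z$ consists of four arcs, smooth away from $x$ and $C^1$ up to $x$, which meet at the angle $\arccos(-1/3)$. The complement of $u(x)$ in $T$ has at least four components.
\end{enumerate}
In particular, $Z$ is a disjoint union of finitely many points, finitely many smooth circles, and a finite four-valent graph.
\end{thm}

Call $T$ \emph{trivalent} if the complement of every point has at most three components. For such trees the expectation mentioned above is correct.

\begin{thm}\label{thm:trivalent}
If $T$ is trivalent and $g \in \cR$, then $Z$ is the disjoint union of a smooth link, along which $v$ vanishes to order exactly $1/2$, and finitely many non-degenerate ordinary zeroes.
\end{thm}

\begin{rem}
For general trees the points of type (3) cannot be left out; see Remark \ref{rem:example}. Adding to $\cR$ the interior of the complement of $\cM$, we obtain an open and dense subset of the space of all metrics on which the branch set of $v$ is as described. This subset depends on $T$. By Baire's theorem, any countable family of trees can be treated at once.
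\end{rem}

\subsection*{Flat connections and Seiberg--Witten theory}
A completely reducible representation $\pi_1(Y) \to \SL_2(\C)$ and a metric determine a stable flat connection $A + i\Phi$. If the representation is real, they also determine a solution of the Seiberg--Witten equations with two spinors,
\begin{equation}\label{eqn:sw}
\slashed{D}_{A \otimes B} \Psi = 0, \qquad F_A = \Psi\Psi^* - \tfrac12 |\Psi|^2 .
\end{equation}
Here the auxiliary $\mathrm{SU}(2)$ bundle is the spinor bundle, $B$ is the spin connection, and $|\Psi|$ is a constant multiple of $|\Phi|$ \cite{haydys}.

\begin{thm}\label{thm:gauge}
Let $\rho_i$ be completely reducible representations converging to the point of the Morgan--Shalen boundary given by $T$, and let $g \in \cR$. Then the singular set of the corresponding sequence of stable flat connections is as described in Theorems \ref{thm:main} and \ref{thm:trivalent}. If the $\rho_i$ are real, the same holds for the corresponding sequence of solutions to \eqref{eqn:sw}.
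\end{thm}

If $b_1(Y) = 0$ and the character variety has dimension at most one, then its boundary is finite, and one open and dense set of metrics serves for all divergent sequences. Our method depends on the convexity of the energy of maps into trees. It does not apply to \eqref{eqn:sw} with a general connection $B$, nor to $\Z_2$ harmonic one-forms which do not come from trees.

\subsection*{Regularity theory}
Several known results describe $Z$ near a point whose model is prescribed. Li, Parise, and Zhang proved that the branch set of a $\Z_2$ harmonic spinor is smooth near every point of frequency $1/2$ \cite{lpz}; we use their theorem for the smoothness of the edges. For harmonic maps from Euclidean domains into trees and for optimal partitions, triple junctions are treated in \cite{ov} and tetrahedral junctions in \cite{tj}. The tetrahedral cone was shown to be rigid in \cite{ch1}. Perturbations of forms whose branch set is already smooth are studied in \cite{chen, hs}. Theorem \ref{thm:main} starts from an arbitrary $Z$ and removes every other model. Its conclusion is that of Taylor's theorem on soap films \cite{taylor}, except that here it holds only for generic metrics.

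\subsection*{Outline of the proof}
The vanishing order of $u_g$ is upper semicontinuous. Hence, for a Baire generic metric, every zero of $v$ survives all small perturbations without losing its order. Let $x$ be such a zero, $\nu$ its order, and $\cone$ the tangent cone. By changing the metric away from $x$ we can excite any harmonic section of the line bundle of $\cone$. A section of degree less than $\nu$ destroys the zero, unless it is compensated by moving $x$. There are only three translations, so there can be at most three such sections. This use of slowly decaying Jacobi fields goes back to the theory of minimal hypersurfaces \cite{hardt-simon, li-wang}.

Two estimates, proved in section \ref{sec:apriori}, make the argument work with no knowledge of $Z$. The first says that the difference of two harmonic maps cannot concentrate on $Z$. The second says that a perturbed map which keeps the order $\nu$ stays close to $\cone$ at all scales. It follows Simon's method \cite{simon}, but the rays of $\cone$ may split, so the problem is not real analytic. We show that it is definable in an o-minimal structure and then adapt Kurdyka's proof of the {\L}ojasiewicz inequality \cite{kurdyka}.

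In section \ref{sec:cones} we classify the cones with at most three slow sections. Apart from the triple cone, such a cone has four rays, and its partial derivatives form a triple ground state of a twisted Laplacian on $S^2$. If the four rays were not symmetric, then they and their mirror image would give a ground state of multiplicity six on a double cover of $S^2$. We exclude this by S\'evennec's topological method \cite{sevennec}. Section \ref{sec:proofs} contains the perturbation argument.

\section{Background and notation}\label{sec:background}

We write $\Delta = d^*d$ and $\| f \|_r^2 = r^{-3} \int_{B_r} |f|^2$, where $B_r$ is the ball about the origin. The distance in $T$ is denoted by $|p-q|$, and $\|u-u'\|_r$ is the norm of the function $|u-u'|$. A metric $g$ is determined by $a = \sqrt{\det g}\, g^{-1}$, which can be any positive symmetric tensor density. A map into $T$ is \emph{harmonic} if it locally minimises $\int a(du,du)$. The notation $u_i \to u$ means that $u_i$ is harmonic for a metric $g_i$, that $g_i \to g$ smoothly, and that $u_i$ converges locally uniformly to a non-constant map $u$. Domains are connected, and the positive constants $c$ and $C$ may vary.

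\subsection*{Harmonic maps into trees}
We use the following facts about non-constant harmonic maps.

(F1) \cite{gs, ks1} The map $u$ is locally Lipschitz and pulls back convex functions to subharmonic ones. The quotient $r\int_{B_r(x)} |du|^2 / \int_{\partial B_r(x)} |u-u(x)|^2$ is non-decreasing up to a factor $e^{Cr}$. Its limit is the \emph{order} $\ord(x) \geq 1$. If $u_i \to u$, then $u$ is harmonic and these quotients converge. Thus the order is upper semicontinuous jointly in the map and the point. Moreover, on small balls, uniformly in $i$ and locally uniformly in $x$,
\begin{equation}\label{eqn:doubling}
\osc_{B_{2r}(x)} u_i + r \sup_{B_r(x)} |du_i| \leq C \osc_{B_r(x)} u_i \leq C' r^{\ord_{u_i}(x)} .
\end{equation}

(F2) \cite{gs, sun, hwz} The set $Z = \{ \ord > 1\}$ is closed. Near any other point, $u$ is a harmonic function without critical points with values in a segment of $T$. The orientations of these segments define $\ell$, and $v = du$ is a $\Z_2$ harmonic one-form with zero set $Z$.

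(F3) \cite{taubes2, zhang} The set $Z$ has locally finite length. We have $\sup_{B_r} |v| \leq C\|v\|_{2r}$. The frequency $r \int_{B_r(x)} |\nabla v|^2 / \int_{\partial B_r(x)} |v|^2$ is almost monotone, and for $x \in Z$ its limit is $\ord(x) - 1 \geq 1/2$.

In particular, $Z$ has capacity zero and disconnects no open set. By a $W^{1,2}$ section of $\ell$ we mean one for which $w$ and $dw$ are square integrable. Those vanishing near $Z$ are dense, and $|w|$ is an ordinary $W^{1,2}$ function.

The next lemma combines Sun's finiteness theorem \cite{sun} with a version of the clean-up lemma of \cite{ckl}.

\begin{lem}\label{lem:cleanup}
Suppose that $u_i \to u$ and that $r$ is small. If $H$ is a component of $T \setminus \{p\}$ and $u(y) \in H$, then
\begin{equation}\label{eqn:nondegenerate}
\sup_{B_r(y)} \dist(u, T \setminus H) \geq c \sup_{B_r(y)} |u-p| .
\end{equation}
The same holds for $u_i$, with $c$ independent of $i$, $r$, and $H$. Moreover, $u(\overline B_{2r}(x))$ is a finite tree which contains $u_i(\overline B_r(x))$ for all large $i$.
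\end{lem}

\begin{proof}
Denote the two suprema in \eqref{eqn:nondegenerate} by $M(r)$ and $S(r)$. By \eqref{eqn:doubling}, the supremum of $|u-p|$ over a ball is comparable with that over the concentric ball of half the radius. Using also the Lipschitz bound, we see that every ball of radius $\rho$ in $B_r(y)$ contains a ball of radius $c\rho$ on which $|u-p| \geq c(\rho/r)^C S(r)$. Removing such balls at successive scales shows that the set where $|u-p| \leq \mu S(r)$ fills at most a fraction $\theta(\mu)$ of $B_r(y)$, where $\theta(\mu) \to 0$ as $\mu \to 0$.

Suppose that $M(r) \leq \mu S(r)$. The subharmonic function $\dist(u, T \setminus H)$ then vanishes outside that set. If $\mu$ is small, the mean value inequality gives $M(r/2) \leq C\theta(\mu) M(r) \leq \mu S(r/2)$. By induction the same inequality holds at arbitrarily small radii, where in fact $M = S > 0$. This proves \eqref{eqn:nondegenerate}.

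By \eqref{eqn:doubling} and \eqref{eqn:nondegenerate}, if $H$ meets $T' = u(\overline B_{2r}(x))$, then $u^{-1}(H)$ contains a ball of radius $cr$ in $B_{4r}(x)$. So $T'$ meets only a bounded number of pairwise disjoint sets $H$, and is a finite tree. Finally, suppose that $y \in \overline B_r(x)$ and that $u_i(y)$ lies in a component $H$ of $T \setminus T'$. Then $\sup_{B_r(y)} |u_i - u| \geq c \osc_{B_r(y)} u_i$, which is impossible for large $i$.
\end{proof}

It follows that the image of a small ball about $x$ is a star with centre $u(x)$, whose number of legs is eventually independent of the radius. We call this number the \emph{valence} $\val(x) \geq 2$, and we let $T_x$ be the star with that many infinite legs. If $\val(x) = 2$, then $u$ is an ordinary harmonic function near $x$.

If $u_i \to u$ and $x_i \to x$, then for large $i$ the map $u_i$ sends a fixed neighbourhood of $x$ into the same star. Hence $\val(x_i) \leq \val(x)$, and $\val(x_i) \geq 3$ implies $u_i(x_i) = u(x)$. Locally away from $Z$, the maps $u_i$ and $u$ take values in one segment, so the convergence is smooth there and $u_i - u$ is a section of $\ell$.

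\subsection*{Cones}
Let $x \in Z$ and $\nu = \ord(x)$, and use coordinates in which $g(x)$ is Euclidean. The \emph{rescalings} of $u$ about $x$ are the maps $u(x + r\,\cdot)$, dilated in $T_x$ so that the distance from the centre has $\| \cdot \|_1$-norm one. As $r \to 0$ they subconverge to a harmonic map $\cone \colon \R^3 \to T_x$ which is homogeneous of degree $\nu$. We call it a \emph{tangent cone}. By \eqref{eqn:nondegenerate} it meets every leg.

The zero set $Z_\cone$ of $d\cone$ consists of the origin and finitely many rays \cite{taubes2}. Let $P \subset S^2$ be the set of rays with monodromy $-1$, and let $\ell_P$ be the corresponding flat line bundle. Then $d\cone = d\phi$ for the homogeneous harmonic section $\phi = \nu^{-1} d\cone(r\partial_r)$ of $\ell_P$, and $|\phi|$ is the distance of $\cone$ from the centre. Adjacent nodal domains of $\phi$ are mapped to different legs.

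Write the eigenvalues of $\Delta$ on $W^{1,2}(S^2, \ell_P)$ as $\nu_j(\nu_j+1)$ with $0 \leq \nu_1 \leq \nu_2 \leq \dots$, and let $f_j$ be the eigensections. Every harmonic $W^{1,2}$ section over $B_1$ is a sum $\sum c_j r^{\nu_j} f_j$. We say that $\cone$ is \emph{stable} if it meets at least three legs and $\nu_4 \geq \nu$.

We need two facts about an eigensection $f$ on $\Sigma = S^2$ or on a branched cover $\Sigma$ of $S^2$; compare \cite{hhoo}. First, if $m$ eigenvalues lie strictly below that of $f$, then Courant's argument shows that $f$ has at most $m+1$ nodal domains. Second, passing to a local double cover, where $f$ is real analytic, we find that near each zero $f = \re(bz^{k/2}) + O(|z|^{k/2+1})$ with $b \neq 0$. The integer $k$ is odd exactly at the points with monodromy $-1$, and the expansion can be differentiated. The nodal set is therefore a finite graph, of valence $k$ at this point, and
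\begin{equation}\label{eqn:euler}
\chi\big(\Sigma \setminus f^{-1}(0)\big) = \chi(\Sigma) + \sum (k/2 - 1).
\end{equation}
The left-hand side is at most the number of nodal domains.

\section{A priori estimates}\label{sec:apriori}

\subsection*{Differences of harmonic maps}

\begin{prop}\label{prop:linear}
Suppose that $u_i \to u$ and $u_i' \to u$ on $\Omega$. Let $\epsilon_i > 0$ be such that $|u_i' - u_i|/\epsilon_i$ is bounded in $L^2(\Omega)$ and $(a_i' - a_i)/\epsilon_i \to \dot a$ uniformly. Then a subsequence of $(u_i' - u_i)/\epsilon_i$ converges in $L^2_{\loc}(\Omega \setminus Z)$ to a section $w \in W^{1,2}_{\loc}(\Omega, \ell)$ satisfying
\begin{equation}\label{eqn:jacobi}
\dv(a\, dw + \dot a\, v) = 0,
\end{equation}
and $|u_i' - u_i|/\epsilon_i \to |w|$ in $L^2_{\loc}(\Omega)$. For equivariant maps we may take $\Omega = Y$.
\end{prop}

\begin{proof}
Let $u$ and $u'$ be any two non-constant maps which are harmonic for $a$ and $a'$. Locally their images lie in a finite tree, and the preimages of its vertices have measure zero. So near almost every point both maps take values in one segment, where $w = u' - u$ makes sense.

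Let $\eta \geq 0$ be a test function. Move $u$ towards $u'$ by the fraction $t\eta$ of the geodesic joining them, and likewise $u'$ towards $u$. Differentiating the energies at $t = 0$ gives
\begin{equation}\label{eqn:variation}
\int a(du, d(\eta w)) \geq 0 \geq \int a'(du', d(\eta w)).
\end{equation}
Hence $\int a(dw, d(\eta w)) \leq \int (a-a')(du', d(\eta w))$. For $\eta = \chi^2$ we obtain
\begin{equation}\label{eqn:caccioppoli}
\int \chi^2 \big| d|u'-u| \big|^2 \leq C \int |d\chi|^2 |u'-u|^2 + \chi^2 |a'-a|^2 |du'|^2 .
\end{equation}
As \eqref{eqn:variation} is linear in $\eta$, for equivariant maps we may take $\chi = 1$ on $Y$.

Thus $|u_i' - u_i|/\epsilon_i$ is bounded in $W^{1,2}_{\loc}(\Omega)$, and Rellich's theorem gives both statements about convergence. Away from $Z$, equation \eqref{eqn:jacobi} follows by subtracting the equations for $u_i$ and $u_i'$. It extends to all $W^{1,2}$ test sections because $Z$ has capacity zero.
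\end{proof}

If $g \in \cM$, then $\ell$ has no parallel sections. The Rellich and Sobolev theorems then give
\begin{equation}\label{eqn:sobolev}
\| w \|_{L^6(Y)} \leq C \| dw \|_{L^2(Y)} \qquad \text{for } w \in W^{1,2}(Y, \ell).
\end{equation}
So \eqref{eqn:jacobi} has a unique solution on $Y$, which we call the \emph{Jacobi field} of $\dot a$.

\begin{prop}\label{prop:metric}
The set $\cM$ is open. For $g \in \cM$ the map $u_g$ is unique and depends continuously on $g$. Suppose that $g_i, g_i' \to g \in \cM$ and $(a_i' - a_i)/\epsilon_i \to \dot a$ uniformly. Then $(u_{g_i'} - u_{g_i})/\epsilon_i$ converges to the Jacobi field of $\dot a$, in the sense of Proposition \ref{prop:linear}.
\end{prop}

\begin{proof}
Let $u$ be an equivariant harmonic map for $g$ with $\ell$ non-trivial, and let $u_i$ be equivariant harmonic maps for $g_i \to g$. They minimise energy, so they are uniformly Lipschitz. By \eqref{eqn:caccioppoli} the oscillation of $|u_i - u|$ tends to zero.

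Suppose that $|u_i - u| \geq c > 0$ along a subsequence. Let $B$ be a ball away from $Z$, so small that $u(\overline B)$ is a segment disjoint from $u_i(\overline B)$. Let $p_i$ be the point of this segment nearest to $u_i(\overline B)$. On $B$ we have $|u - u_i| = |u - p_i| + |p_i - u_i|$, and the last term is subharmonic for $g_i$. If $p$ is a limit of $p_i$, it follows that $|u-p|$ is superharmonic, hence positive, on $B$. So $p$ is an endpoint of the segment.

For large $i$, the direction from $u$ to $u_i$ is therefore a constant orientation of the segment over the concentric half of $B$. This trivialises $\ell$ over any given compact subset of $Y \setminus Z$, a contradiction. Hence $u_i \to u$, which proves the first two statements.

In the last statement, $|u_{g_i'} - u_{g_i}|/\epsilon_i$ is bounded in $L^2$. Otherwise we could divide by its norm and obtain from Proposition \ref{prop:linear} a non-zero Jacobi field of $\dot a = 0$. Now apply Proposition \ref{prop:linear} again.
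\end{proof}

\subsection*{Convergence to the tangent cone}

\begin{prop}\label{prop:cone}
Suppose that $u_i \to u$ and $x_i \to x$, with $\val(x_i) \geq 3$ and $\ord(x_i) \to \ord(x)$. Then $u$ has a unique tangent cone $\cone$ at $x$, and $\ord(x_i) = \ord(x)$ for large $i$. For every sequence $r_i \to 0$, the rescalings of $u_i$ about $x_i$ by $r_i$ converge to $\cone$.
\end{prop}

We first prove two lemmas on the sphere. Fix $\mu > 0$. For sections $\psi$ of a flat line bundle tensored with the quaternions $\HH$, set
\[ F(\psi) = \int_{S^2} |\nabla \psi|^2 - \mu(\mu+1) |\psi|^2 . \]
\emph{Definable} will mean definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, which contains the exponential function and all real analytic functions on compact cubes. Definable sets are closed under first-order constructions. A definable family of non-empty sets has a definable section. A definable function on $(0,1)$ is $C^1$ and monotone near $0$. See \cite{dm} for these facts.

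\begin{lem}\label{lem:definable}
Let $d$ be even and $P^0 \in (S^2)^d$. There are a union $D$ of small discs about the entries of $P^0$, a semialgebraic neighbourhood $\mathcal U$ of $P^0$, and an $L^2$-bounded linear map $\Pi$ into some $\R^n$, depending only on the restriction of a section to $S^2 \setminus D$, with the following properties. For $P \in \mathcal U$ with distinct entries, the form $F + |\Pi \cdot|^2$ is uniformly coercive on $W^{1,2}(S^2, \ell_P \otimes \HH)$, and the function
\[ G(P,\xi) = \min_\psi \left( F(\psi) + |\Pi \psi - \xi|^2 \right) \]
is smooth and definable.
\end{lem}

\begin{proof}
Outside $D$ the bundle $\ell_P$ does not depend on $P$. If $D$ is small, then $\int_D |\psi|^2$ is a small multiple of $\|\psi\|_{W^{1,2}}^2$, by the Sobolev inequality for $|\psi|$. By Rellich's theorem, the same is true of $\int_{S^2 \setminus D} |\psi|^2$ up to the squares of finitely many linear functionals. This gives $\Pi$. Pulling back by a smooth family of diffeomorphisms shows that $G$ is smooth. For definability we may work with real sections.

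Call a map from a definable set into a Banach space \emph{tame} if the set is a finite union of definable pieces, on each of which the map is a composition $\mathcal F \circ y$. Here $y$ is definable with values in a compact subset of some $\R^N$, and $\mathcal F$ is real analytic near that subset. Tame functions are definable, and sums and products of tame maps are tame. Suppose that a tame family of quadratic forms on $H_0 \oplus H_1$ is uniformly coercive on $H_0$. Then minimising over $H_0$ gives a tame family of forms on $H_1$, because inversion of operators is analytic.

Give the unit disc the metric $4b^2 (1 + b^2|z|^2)^{-2}|dz|^2$, which makes it a spherical cap. Here $0 < b \leq b_0$, and $b_0$ is so small that $F$ is uniformly coercive on sections vanishing on the boundary. Let $P$ be a $d$-tuple of distinct points of $\{ |z| \leq 1/4\}$ with $p_1 = 0$; now $d$ may be odd. Let $\Lambda_d(b,P)$ be the quadratic form on $H^{1/2}$ boundary values given by the minimum of $F$ over all extensions to sections of $\ell_P$. We show by induction that $\Lambda_d$ is tame. For $d = 1$ it is analytic in $b$. For $d \geq 2$ put $\tau = 4 \max |p_j|$.

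Consider first the region $\tau \geq \tau_0$, for any fixed $\tau_0 > 0$. By compactness it is enough to work near one point of its closure. There the entries of $P$ form at least two clusters. In each cluster choose one entry $p$ and set
\[ \zeta = \frac{z-p}{\epsilon(1 + b^2 \bar p z)}, \]
with $\epsilon$ small and fixed. This change of coordinate comes from a rotation of the sphere, so $\{|\zeta| \leq 1\}$ is a disc as above, with parameter $b\epsilon$ and fewer than $d$ points. Its form is tame by induction.

The complement of these discs is identified with a fixed domain by diffeomorphisms which depend analytically on $b$ and the chosen entries, and which preserve the coordinates $z$ and $\zeta$ on the boundary circles. The integral over the complement is thus an analytic family of forms on a fixed Sobolev space. We add the forms of the discs and minimise over the sections with given values on $|z| = 1$. The result is $\Lambda_d$, which is therefore tame.

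For $\tau < \tau_0$ cut along $|z| = \tau$. The inner disc contributes $\Lambda_d(b\tau, P/\tau)$, which is tame by the previous case. It remains to treat the annulus. Its form is diagonal with respect to the Fourier modes $e^{\pm im\theta}$, where $m \in \frac12 \Z$ and $m \geq 0$. The radial equation has a solution $r^m \chi_m(b^2r^2)$, where
\[ x\partial_x (x\partial_x + m)\chi_m = -\mu(\mu+1) x (1+x)^{-2} \chi_m, \qquad \chi_m(0) = 1. \]
The recursion for the Taylor coefficients shows that $\chi_m$ is holomorphic, with $|\chi_m - 1| \leq 1/2$, on a disc independent of $m$. Write a competitor as a multiple of this solution and integrate by parts. For boundary values $f_1$ and $f_\tau$, the minimum is
\begin{equation}\label{eqn:annulus}
\kappa_m(b^2) f_1^2 - \kappa_m(b^2\tau^2) f_\tau^2 + \frac{1}{J_m} \left( \frac{\tau^m f_1}{\chi_m(b^2)} - \frac{f_\tau}{\chi_m(b^2\tau^2)} \right)^2 .
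\end{equation}
Here $\kappa_m = m + 2x\chi_m'/\chi_m$ and, if $\chi_m^{-2} = \sum_k c_k x^k$,
\[ J_m = \tau^{2m} \int_\tau^1 \frac{dr}{r^{2m+1} \chi_m(b^2r^2)^2} = \sum_{k \neq m} c_k b^{2k} \frac{\tau^{2k} - \tau^{2m}}{2(m-k)} - c_m b^{2m} \tau^{2m} \log \tau . \]
The last term is absent if $m \notin \Z$. We have $c_0 = 1$ and $|c_k| \leq C^k$ uniformly in $m$, and $|m/(m-k)| \leq 1+2k$.

Put $y = (b, \tau^{1/2}, \tau \log \tau, 1/\log \tau)$. The functions $2mJ_m$ for $m>0$, and $-J_0/\log\tau$, are holomorphic in $y$ and within $1/2$ of $1$ on a fixed polydisc about the origin. Hence the coefficients of \eqref{eqn:annulus} are holomorphic on this polydisc and bounded by $C(1+m)$. So for small $b_0$ and $\tau_0$ the form of the annulus on $H^{1/2} \oplus H^{1/2}$ is tame. This completes the induction.

Finally, cut out of $S^2$ a cap inside $D$ about one entry of each cluster of $P$. The argument given for $\tau \geq \tau_0$ shows that the coefficients of the quadratic form $G(P, \cdot)$ are tame.
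\end{proof}

Let $e_1, e_2, e_3$ be the imaginary units of $\HH$, acting on the left, and put
\[ \cD = \sum_j e_j (x \times \nabla)_j, \qquad L = \cD - \mu. \]
The operator $\cD$ is symmetric on $S^2$ and satisfies $\cD(\cD+1) = \Delta$. In an orthonormal frame $\cD = c_1\nabla_1 + c_2\nabla_2$, where $c_1$ and $c_2$ are orthogonal imaginary unit quaternions. For $W^{1,2}$ limits of sections vanishing near the singular set of the line bundle, we have
\begin{equation}\label{eqn:weitzenbock}
\langle \nabla \psi, \nabla \psi' \rangle = \langle (\cD+1)\psi, \cD\psi' \rangle, \qquad F(\psi,\psi') = \langle L\psi, (L + 2\mu+1)\psi' \rangle .
\end{equation}
In the rest of this section, unmarked norms are those of $L^2(S^2)$.

\begin{lem}\label{lem:lojasiewicz}
Given $\mu$ and $\Lambda$, there is a non-decreasing function $\omega \geq 0$ with $\int_0^1 \omega(t) t^{-2}\,dt < \infty$ and the following property. Let $Z \subset S^2$ be closed, let $\ell$ be a flat Euclidean line bundle over $S^2 \setminus Z$, and let $\psi$ be a smooth section of $\ell \otimes \HH$ with
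\[ \|\psi\| = 1, \qquad \nabla \psi \in L^2, \qquad |\psi| \leq \Lambda \dist(\cdot, Z)^{1/2}. \]
Then $|\langle L\psi, \psi\rangle| \leq \omega(\|L\psi\|)$.
\end{lem}

\begin{proof}
We may assume that $\delta = \|L\psi\|$ is small and positive. Let $\chi$ be a smooth function which vanishes on $[0,2]$ and equals $1$ on $[3,\infty)$. The sections $\chi(|\psi|/t)\psi$ converge to $\psi$ in $W^{1,2}$ as $t \to 0$, so \eqref{eqn:weitzenbock} applies.

\setcounter{step}{0}
\begin{step}[A bounded number of branch points]
Put $q = \delta^2 + |\psi|^2$ and apply the first identity in \eqref{eqn:weitzenbock} with $\psi' = \psi/q$. In a frame whose first vector points along $\nabla q$, it reads
\[ \int \frac{|\nabla\psi|^2}{q} + \frac{|\nabla q|\, (c_2\nabla_2\psi) \cdot (c_1\psi)}{q^2} = \int \frac{(\cD+1)\psi \cdot \cD\psi}{q} . \]
The right-hand side is at most $C\int (|\psi|^2 + |L\psi|^2)/q \leq C$. The second numerator on the left is at most $2|\psi|^2 |\nabla_1\psi| |\nabla_2\psi| \leq |\psi|^2|\nabla\psi|^2$ in absolute value. Hence $\int \delta^2 |\nabla\psi|^2/q^2 \leq C$, and so
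\begin{equation}\label{eqn:sublevel}
\int_{|\psi| \leq 3\delta} |\nabla\psi|^2 \leq C\delta^2 .
\end{equation}
Thus $\psi_1 = \chi(|\psi|/\delta)\psi$ satisfies $\|\psi_1 - \psi\|_{W^{1,2}} \leq C\delta$. By \eqref{eqn:weitzenbock},
\begin{equation}\label{eqn:cutoff}
\|L\psi_1\| \leq C\delta, \qquad F(\psi_1) = (2\mu+1)\langle L\psi,\psi\rangle + O(\delta^2).
\end{equation}

Extend $|\psi|$ by zero over $Z$ and choose a regular value $t \in (\delta, 2\delta)$. Call a component of $\{|\psi| < t\}$ \emph{odd} if the product of the monodromies along its boundary circles is $-1$. An odd component meets $Z$. For almost every $t' \in (0,t)$ it contains a circle of $\{|\psi| = t'\}$ with monodromy $-1$, along which $\int |\nabla\psi| \geq \pi t'$. By the coarea formula it contributes at least $\pi\delta^2/2$ to \eqref{eqn:sublevel}. So there are at most $C$ odd components.

Let $P$ consist of one point of $Z$ from each of them. The bundles $\ell$ and $\ell_P$ have the same monodromy along every simple loop in $\{|\psi| \geq t\}$, so we may regard $\psi_1$ as a section of $\ell_P \otimes \HH$. With $\rho = \dist(\cdot, P)$, the H\"older bound gives
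\begin{equation}\label{eqn:separation}
|\psi_1| \leq C\rho^{1/2}, \qquad |p_j - p_k| \geq c\delta^2 \quad \text{for } j \neq k.
\end{equation}
\end{step}

\begin{step}[An almost critical point of $G$]
Finitely many of the neighbourhoods in Lemma \ref{lem:definable} cover all possible $P$, so we may fix one. Let $\xi = \Pi\psi_1$ and let $\psi_* = \psi_1 + h$ be the minimiser defining $G(P,\xi)$. Then $F(h) + |\Pi h|^2 = -F(\psi_1,h)$, so $\|h\|_{W^{1,2}} \leq C\delta$ by \eqref{eqn:weitzenbock}. Consequently
\begin{equation}\label{eqn:reduced}
G(P,\xi) = F(\psi_1) + O(\delta^2), \qquad |\partial_\xi G| + \|L\psi_*\| \leq C\delta .
\end{equation}
Measure tangent vectors by
\[ |(\dot P, \dot\xi)|_P = |\dot\xi| + \sum_j |\dot p_j| + \sum_{j<k} |\dot p_j - \dot p_k|\, |p_j - p_k|^{-3/4} . \]
We claim that
\begin{equation}\label{eqn:gradient}
|dG(\dot P,\dot\xi)| \leq C\delta\, |(\dot P,\dot\xi)|_P .
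\end{equation}

It suffices to consider $|(\dot P, 0)|_P = 1$. Put $\theta_j = |x-p_j|^{-2}/\sum_k |x-p_k|^{-2}$. Project $\sum \theta_j \dot p_j$ to $TS^2$ and cut it off inside $D$. This gives a smooth bounded vector field $X$ with $X(p_j) = \dot p_j$. If $p_k$ is nearest to $x$, then $\sum_j \nabla\theta_j\, \dot p_j = \sum_{j \neq k} \nabla\theta_j\, (\dot p_j - \dot p_k)$ and $|\nabla\theta_j| \leq C|x-p_j|^{-1}$. By \eqref{eqn:separation},
\[ |\nabla X| \leq C\zeta, \qquad \text{where } \zeta = (\rho + \delta^2)^{-1/4}. \]
Since $\psi_*$ is the minimiser, $dG(\dot P,0)$ is the derivative of $F$ when $\psi_*$ is transported by the flow of $X$. The derivative of $\langle L\psi_*,\psi_*\rangle$ is $-2\langle L\psi_*, \nabla_X\psi_*\rangle$. A change of variables bounds the derivative of $\|L\psi_*\|^2$ by $C\int \zeta |L\psi_*| (|\nabla\psi_*| + |\psi_*|)$.

So we need only bound $\zeta(|\nabla\psi_*| + |\psi_*|)$ in $L^2$. For $h$ this follows from $\zeta \leq \delta^{-1/2}$. For $\psi_1$, observe that $(\zeta + |\nabla\zeta|)|\psi_1| \leq C\rho^{-3/4}$ is bounded in $L^2$. Hence, by \eqref{eqn:weitzenbock},
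\[ \|\zeta\nabla\psi_1\| \leq C\|L(\zeta\psi_1)\| + C \leq C\delta^{-1/2}\|L\psi_1\| + C \leq C. \]
This proves \eqref{eqn:gradient}.
\end{step}

\begin{step}[Kurdyka's argument]
With $C$ as above, let $\mathcal A_\delta$ be the set of all $(P,\xi)$ satisfying $|\xi| \leq C$, $|G| \leq C\delta$, and \eqref{eqn:gradient}. These sets form an increasing definable family, and they contain the points with $\xi = 0$. Let $\omega_0(\delta)$ be the supremum of $|G|$ over $\mathcal A_\delta$. Choose a definable curve $\gamma(\delta) \in \mathcal A_\delta$ with $|G(\gamma(\delta))| \geq \omega_0(\delta)/2$.

On some interval $(0,\delta_0)$ the curve is $C^1$, and all coordinates of $\xi$, $p_j$, and $p_j - p_k$ are monotone. Since $|x|^{-3/4}$ is integrable near $0$, the length $\int_0^{\delta_0} |\gamma'|_P$ is finite. As $G(\gamma(\delta)) \to 0$, inequality \eqref{eqn:gradient} gives
\[ \omega_0(\delta) \leq 2C\int_0^\delta t\, |\gamma'(t)|_P \,dt, \qquad \text{hence} \qquad \int_0^{\delta_0} \frac{\omega_0(\delta)}{\delta^2}\, d\delta \leq 2C\int_0^{\delta_0} |\gamma'|_P < \infty . \]
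By \eqref{eqn:cutoff} and \eqref{eqn:reduced}, $|\langle L\psi,\psi\rangle| \leq \omega_0(\delta) + C\delta^2$. \qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
Put $\mu = \ord(x) - 1$. Use normal coordinates for $g_i$ at $x_i$ which converge to normal coordinates at $x$. The components of $v_i$ form an imaginary quaternion, which we denote by $\Psi$. With $s = -\log r$, the equations $dv_i = d^*v_i = 0$ become
\[ \partial_s\Psi = -\cD\Psi + E, \qquad \|E\| \leq Ce^{-s}(\|\cD\Psi\| + \|\Psi\|) \]
for $s$ large, uniformly in $i$. Set
\[ \psi = \Psi/\|\Psi\|, \qquad N = \langle \cD\psi,\psi\rangle, \qquad \delta = \|(\cD - N)\psi\| . \]
By (F3), the integrals $\int_s^{s+1} (N^2 + \delta^2)$ are uniformly bounded. Also by (F3), for almost every $s$ the section $\psi$ satisfies the hypotheses of Lemma \ref{lem:lojasiewicz} with a uniform $\Lambda$.

Approximating $\Psi$ by $\chi(|\Psi|/t)\Psi$, we see that $N$ is absolutely continuous and
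\[ N' = 2\big\langle (\cD-N)\psi, -(\cD-N)\psi + E/\|\Psi\| \big\rangle \leq -\delta^2 + Ce^{-2s}(1+N^2). \]
It follows that $N$ is uniformly bounded. For a suitable constant $C$, the function $W = N - \mu + Ce^{-2s}$ then satisfies
\[ W' \leq -\eta^2, \qquad \|\partial_s\psi\| \leq C\eta, \qquad \text{where } \eta^2 = \delta^2 + e^{-2s}. \]
Moreover, $\int_s^{s+1} N = \log(\|\Psi(s)\|/\|\Psi(s+1)\|) + O(e^{-s})$. This shows that $W(\infty) = \ord(x_i) - \ord(x)$. Since $u_i \to u$, it also shows the following: for every $\epsilon > 0$ and every sufficiently large $s_0$, we have $|W| \leq \epsilon$ on $[s_0,\infty)$ for all large $i$.

Lemma \ref{lem:lojasiewicz} gives $|N-\mu| \leq \omega(\delta + |N-\mu|)$. The conditions on $\omega$ imply that $\omega(t) = o(t)$, so $|N - \mu| \leq \delta$ when $|N-\mu|$ is small. Therefore $|W| \leq \omega_1(\eta)$ on $[s_0,\infty)$, where $\omega_1(t) = \omega(2t) + Ct^2$. Since $\eta \in L^2$, we get $W(\infty) = 0$; that is, $\ord(x_i) = \ord(x)$. Furthermore, $\eta \leq -W'/\eta = -W'\int_\eta^\infty t^{-2}\,dt$, and $t \geq \eta$ implies $W \leq \omega_1(t)$. By Fubini's theorem,
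\[ \int_{s_0}^\infty \|\partial_s\psi\| \,ds \leq C\int_0^\infty \min\{\epsilon, \omega_1(t)\}\, t^{-2} \,dt . \]
The right-hand side tends to zero with $\epsilon$.

For the constant sequence $(u,x)$, this shows that $\psi\otimes\psi$ converges in $L^1(S^2)$ as $s \to \infty$. For the given sequence, it shows that $\psi \otimes \psi$ at $s = -\log r_i$ converges to the same limit. By (F1), any limit of the rescalings of $u_i$ is homogeneous. We have just shown that its section $\phi$ is determined up to sign, so the limit is determined by an assignment of legs to the nodal domains of $\phi$. There are finitely many assignments, and the rescalings depend continuously on $r$. Hence the tangent cone of $u$ is unique. Comparing $u_i$ with $u$ at a fixed small scale, we see in the same way that it is the only possible limit.
\end{proof}

\section{Stable cones}\label{sec:cones}

\begin{prop}\label{prop:classification}
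Up to a rotation and a constant factor, a stable cone is the triple cone, with three legs, or the tetrahedral cone, with four legs. Every homogeneous harmonic $W^{1,2}_{\loc}$ section of $\ell_P$ of degree at most $\nu$ is the derivative of $\phi$ along an infinitesimal similarity of $\R^3$.
\end{prop}

The main point is the following lemma. Multiplicities of ground states of this kind were first studied in \cite{hhoo}, and the second step of the proof is an adaptation of \cite{sevennec}.

\begin{lem}\label{lem:tetrahedron}
If $P \subset S^2$ has four points and $\nu_1 = \nu_2 = \nu_3$, then $P$ is the set of vertices of a regular tetrahedron.
\end{lem}

\begin{proof}
We first show that an isometry $\sigma$ of $S^2$ for which $P \cap \sigma P$ has at least two points must preserve $P$. Suppose instead that $P' = \sigma P$ has exactly $4-j$ points in common with $P$, where $j = 1$ or $j = 2$.

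\setcounter{step}{0}
\begin{step}[A ground state of multiplicity six]
Let $\pi\colon \Sigma \to S^2$ be the double cover branched over the $2j$ points of the symmetric difference of $P$ and $P'$. Then $\chi(\Sigma) = 4-2j$. The bundle $\hat\ell = \pi^*\ell_P$ extends over the ramification points, and it has monodromy $-1$ at the $2(4-j)$ points of $Q = \pi^{-1}(P \cap P')$.

Splitting sections into even and odd parts gives $\pi_*\hat\ell = \ell_P \oplus \ell_{P'}$. So for the pulled back metric the lowest eigenvalue of $\hat\ell$ has multiplicity at least six. Let $S^5$ be the unit sphere in a six-dimensional space of ground states. Every $w \in S^5$ has a single nodal domain. By \eqref{eqn:euler}, the Euler characteristic of this domain is at least $(4-2j) - (4-j) \geq -2$.
\end{step}

\begin{step}[The Borsuk--Ulam theorem]
Let $X \to \Sigma \setminus Q$ be the double cover defined by $\hat\ell$, with involution $\iota$. Regard $w$ as an odd function on $X$ and put $U_w = \{w > 0\}$. This set is homeomorphic to the nodal domain, and $U_{-w} = \iota U_w$. Its complement $\overline{U_{-w}}$ is connected, and it is non-compact because nodal lines run into the punctures.

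Let $K \subset U_w$ be a compact subsurface whose complement in $U_w$ is a union of collars. Then no component of $X \setminus K$ is relatively compact. In particular, $\pi_1(K) \to \pi_1(X)$ is injective. If $w'$ is near $w$, then $K \subset U_{w'}$, and each component of $U_{w'} \setminus \operatorname{int} K$ is a non-compact surface with non-empty boundary. Hence $\chi(U_{w'}) \leq \chi(U_w)$, with equality only if all these components are collars.

Thus $S^5$ is the union of the four locally closed symmetric sets
\[ A_k = \{ w : \chi(U_w) = k \}, \qquad k = 1, 0, -1, -2. \]
On each of them, the set $\mathcal L_w$ of free homotopy classes of loops in $X$ which are represented in $U_w$ is locally constant.

We claim that $\mathcal L_w \neq \mathcal L_{-w}$ if $k \leq 0$. For $k < 0$, the surface $U_w$ contains a loop with an essential self-intersection. Such a loop is not homotopic to a loop disjoint from it. For $k = 0$, equality would mean that the core $c$ of $U_w$ and the curve $\iota c$ bound an annulus $A$. Then $\iota A = A$, since otherwise $A \cup \iota A$ would be a closed surface. So $A/\iota$ would be an orientable surface with $\chi = 0$ and one boundary circle, which is impossible. Consequently there are odd continuous maps $A_k \to \{\pm1\}$ for $k = 0,-1,-2$.

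To deal with $A_1$, choose a map $h \colon X \to S^1$ with $h \circ \iota = -h$. It exists because $\hat\ell \otimes \C$ is trivial over $\Sigma \setminus Q$. On the disc $U_w$ write $h = e^{i\theta_w}$ with $\theta_w$ continuous. Let $\bar\theta_w$ be the mean of $\theta_w$ with respect to the compactly supported weight $(w - \frac12\max w)_+$. Then $w \mapsto e^{i\bar\theta_w}$ is an odd continuous map $A_1 \to S^1$.

Extend these four maps to odd maps without zeroes on open neighbourhoods of the sets $A_k$, and multiply them by an even partition of unity. Together they form an odd continuous map from $S^5$ to $\R^2 \oplus \R \oplus \R \oplus \R$ without zeroes. This contradicts the Borsuk--Ulam theorem.
\end{step}

\begin{step}[Symmetry]
No two points of $P$ are antipodal, for otherwise all rotations about their axis would preserve $P$. Suppose that $P$ lies on a great circle. The reflection which exchanges two of its points preserves $P$. It must also exchange the other two, since they are not antipodal. A product of two such reflections is a rotation of the circle exchanging two points of $P$, and these are then antipodal.

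So $P$ does not lie on a great circle. The reflection in the plane spanned by two of its points preserves $P$, and therefore exchanges the other two. Every transposition of $P$ is thus induced by an isometry, and all six distances are equal. \qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:classification}]
If $P$ were empty, we would have $\nu \geq 2$ and $\nu_4 = 1$. So $P$ is not empty. By Courant's theorem $\phi$ has at most four nodal domains. At the points of $P$ we have $k \geq 3$, because $d\phi$ vanishes there.

Suppose that $\phi$ is invariant under translation in some direction. Then $\phi = \re(bz^{k/2})$ with $k$ odd, and $k = 3$ by the nodal count. By separation of variables on $\C \times \R \ni (z,t)$, the sections of degree at most $3/2$ are spanned by $\re(cz^{1/2})$, $t\re(cz^{1/2})$, and $\re(cz^{3/2})$. They come from translations, rotations, and dilations.

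Otherwise the derivatives $\partial_e\phi$, $e \in \R^3$, form a three-dimensional space of $W^{1,2}$ eigensections of degree $\nu - 1$. By stability they are all the sections of degree less than $\nu$. So they are the ground states, and each non-zero one has a single nodal domain. If $P$ had two points, some ground state would have $k \geq 3$ at one of them, and so two nodal domains by \eqref{eqn:euler}.

Now \eqref{eqn:euler}, applied to $\phi$, shows that $P = \{p_1,\dots,p_4\}$, that $k=3$ at these points, and that the nodal graph is connected and has no other vertices. By Lemma \ref{lem:tetrahedron}, $P$ is a regular tetrahedron.

Let $z_j$ be a unitary complex coordinate on $p_j^\perp$, regarded as a linear function on $\R^3$. Near $p_j$ the leading term of $\phi$ is $\re(b_jz_j^{3/2})$ with $b_j \neq 0$. A harmonic section $w$ of degree $\nu$ is $\re(A_jz_j^{1/2}) + O(|z_j|^{3/2})$ there. Suppose that all $A_j$ vanish. Then the derivatives of $w$ are ground states, so $\partial_ew = \partial_{Me}\phi$ for some matrix $M$. Comparing the terms $z_j^{1/2}$ for $e = p_j$, we see that each $p_j$ is an eigenvector of $M$. So $M$ is scalar and $w \in \R\phi$.

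In particular, the nodal graph is invariant under all symmetries of $P$. A reflection fixing $p_1$ preserves one of the three edges leaving $p_1$, and so fixes it pointwise. The edges are therefore arcs of great circles joining the points of $P$. They are the short arcs, since the long ones leaving $p_1$ would meet at $-p_1$. Thus $\phi$ is the tetrahedral cone. Its four nodal domains are pairwise adjacent, so they are mapped to four different legs.

For a general $w$ of degree $\nu$, apply Green's formula to $\partial_ew$ and $\partial_e\phi$ on the complement of small discs about $P$. The two sections have the same eigenvalue. Their leading terms are $\frac12\re(A_jz_j(e)z_j^{-1/2})$ and $\frac32\re(b_jz_j(e)z_j^{1/2})$. In the limit we get
\begin{equation}\label{eqn:balance}
\sum_{j=1}^4 \re\big(A_jb_j\,z_j(e)^2\big) = 0 \qquad \text{for all } e \in \R^3.
\end{equation}
The forms $\re(cz_j^2)$ span the five-dimensional space of traceless quadratic forms. Indeed, a form orthogonal to all of them vanishes at eight points of the conic $\sum x_k^2 = 0$ in $\C P^2$, so it is a multiple of $|x|^2$. Hence the solutions $(A_j) \in \C^4$ of \eqref{eqn:balance} form a real space of dimension three. The space of sections of degree $\nu$ therefore has dimension at most four, and it is spanned by $\phi$ and its three rotational derivatives.
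\end{proof}

Next we show that stable cones are preserved under perturbation. This is an excess decay argument of a standard kind; for the Euclidean metric compare \cite{ov, tj}.

\begin{prop}\label{prop:regularity}
Suppose that $u$ has a stable tangent cone $\cone$ at $x$. Then $x$ is of type (2) or (3) in Theorem \ref{thm:main}. If $u_i \to u$ and $y_i \to x$, where $y_i$ is a zero of $du_i$, then for large $i$ the map $u_i$ has a stable tangent cone at $y_i$.
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}[Decay]
Suppose first that $u_i \to \cone$ on $B_2$, with metrics converging to the Euclidean one. We claim that there are $\alpha > 0$, numbers $\epsilon_i \to 0$, points $x_i \to 0$, and linear maps $L_i \to 1$ which are conformal for $g_i(x_i)$, such that for large $i$
\begin{equation}\label{eqn:decay}
\| u_i(x_i + \cdot) - \cone\circ L_i \|_r \leq \epsilon_i r^{\nu+\alpha} \qquad \text{for } r \leq 1/2 .
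\end{equation}
For the triple cone we can take $x_i$ orthogonal to the axis.

For a point $y$ and a linear map $L$ conformal for $g_i(y)$, put $\mathcal E(y,L,r) = r^{-\nu}\|u_i(y+\cdot) - \cone\circ L\|_r$. Let $\nu^+$ be the least exponent $\nu_j$ greater than $\nu$, and fix $\tau \leq 1/4$ with $\tau^{\nu^+-\nu} \leq 1/4$. There are constants $\epsilon_0$ and $C$ such that the following holds for large $i$ and $r \leq 1$. If
\[ |y| + |L-1| \leq \epsilon_0, \qquad \mathcal E(y,L,r) \leq \epsilon \leq \epsilon_0, \qquad r \sup|\nabla g_i| \leq \epsilon_0\epsilon, \]
then there are $y'$ and $L'$ with
\[ r^{-1}|y'-y| + |L'-L| \leq C\epsilon, \qquad \mathcal E(y',L',\tau r) \leq \epsilon/2 . \]

Indeed, take counterexamples with $i \to \infty$ and $\epsilon_0 \to 0$, and rescale so that $r = 1$. By Proposition \ref{prop:linear}, the differences $\epsilon^{-1}(u_i(y+\cdot) - \cone\circ L)$ subconverge to a harmonic section $w$ of $\ell_P$ with $\|w\|_1 \leq 1$. By Proposition \ref{prop:classification}, we can remove the part of $w$ of degree at most $\nu$ by changing $y$ and $L$ by at most $C\epsilon$. For the triple cone, $y' - y$ can be taken orthogonal to the axis. The remaining part $w^+$ satisfies $\tau^{-\nu}\|w^+\|_\tau \leq 1/4$. A second application of Proposition \ref{prop:linear} gives a contradiction.

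Iterating this statement proves \eqref{eqn:decay} with $\tau^\alpha = 1/2$. Note that $\cone \circ L_i$ is, up to a factor, the tangent cone of $u_i$ at $x_i$.
\end{step}

\begin{step}[The triple cone]
Return to the situation of the proposition, with $\cone$ the triple cone. Let $z_i \to x$ be any sequence, and let $\Pi_i$ be the plane through $z_i$ orthogonal to the axis. Magnify $u_i$ about $z_i$ by scales which tend to zero so slowly that the limit is $\cone$. Step 1 gives points $x_i \in \Pi_i$ with $x_i \to x$. At these points the tangent cones of $u_i$ are triple cones, whose axes converge to that of $\cone$.

Let $y_i \in \Pi_i$ be zeroes of $du_i$ converging to $x$; we may take the scales to be much larger than $|y_i - z_i|$. Then $y_i = x_i$ for large $i$. Otherwise, rescaling by $|y_i - x_i|$ and using \eqref{eqn:decay}, we would find a zero of $d\cone$ off its axis. The choice $z_i = y_i$ proves the second statement of the proposition.

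Taking $u_i = u$, we see that all zeroes near $x$ are branch points of frequency $1/2$. Now $v$ is a $\Z_2$ harmonic spinor for the Clifford module $\R \oplus T^*Y$. By \cite[Theorem 1]{lpz}, quoted in the introduction, $Z$ is a smooth curve near $x$. Its tangent line is the axis.
\end{step}

\begin{step}[The tetrahedral cone]
As before, Step 1 gives points $x_i \to x$ with stable tetrahedral cones. If $y_i \neq x_i$, rescale about $x_i$ by $|y_i - x_i|$. The maps converge to $\cone$, and $y_i$ subconverges to a point on one of its four rays. At that point the tangent cone of $\cone$ is the triple cone, so Step 2 applies.

Finally, apply Step 2 to the rescalings of $u$ about $x$. It shows that $Z$ is a smooth curve in a punctured neighbourhood of $x$. Near each ray, this curve meets every orthogonal plane exactly once, and its tangent line converges to the ray at $x$. This gives the four arcs. \qedhere
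\end{step}
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cR$ be the set of $g \in \cM$ for which every point of $Z$ is of type (1) or has a stable tangent cone. By Propositions \ref{prop:classification} and \ref{prop:regularity}, the metrics in $\cR$ have the required properties. The last assertion of the theorem follows because $Z$ is compact.

The set $\cR$ is open. Indeed, if $g_i \to g \in \cR$, then any sequence of zeroes of $du_{g_i}$ subconverges to a zero of $du_g$. If that zero is of type (1), the maps converge smoothly near it. Otherwise Proposition \ref{prop:regularity} applies. It remains to prove density.

\setcounter{step}{0}
\begin{step}[Persistent zeroes]
Call a zero \emph{degenerate} if it has valence two and $\nabla v$ is not invertible there. Let $B$ run through a countable basis of balls in $Y$, and $q$ through the rationals. Consider the set of $g \in \cM$ for which $\overline B$ contains a point with $\val \geq 3$ and $\ord \geq q$. Consider also the set of $g$ for which $\overline B$ contains a degenerate zero or a point with $\val \geq 3$.

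By Proposition \ref{prop:metric} and the semicontinuity of the order and the valence, all these sets are closed in $\cM$. Their boundaries are nowhere dense. By Baire's theorem it is enough to show that a metric $g$ lying on none of the boundaries belongs to $\cR$.

Fix such a metric and a point $x \in Z$ of order $\nu$. For every sequence $g_i \to g$ the following holds.
\begin{itemize}
\item If $\val(x) \geq 3$, there are points $x_i \to x$ at which $u_{g_i}$ has valence at least three and order tending to $\nu$. By Proposition \ref{prop:cone}, the order is eventually equal to $\nu$.
\item If $x$ is degenerate, there are degenerate zeroes $x_i \to x$ of $du_{g_i}$.
\end{itemize}
Use normal coordinates at $x$, and let $\cone$ be the tangent cone. It is unique by Proposition \ref{prop:cone} or, in valence two, by Taylor's formula.
\end{step}

\begin{step}[Prescribing the Jacobi field]
Let $W = r^{\nu_j}f_j$ be a homogeneous harmonic section of $\ell_P$. We claim that there are sections $W'$, arbitrarily close to $W$ in $L^2(B_1)$, with the following property. For each small $\rho$ there is a smooth $\dot a$, vanishing on $B_{3\rho/2}$, whose Jacobi field $w$ satisfies $w(\rho\,\cdot) \to W'$ as $\rho \to 0$. This means convergence in $L^2_{\loc}(\R^3 \setminus Z_\cone)$ together with a bound in $W^{1,2}_{\loc}(\R^3)$, so the $L^2$ norms over balls converge.

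Let $\chi$ be a cut-off function supported in $B_3$ and equal to $1$ on $B_2$. Approximate $\Delta(\chi W)$ in $L^2$ by a smooth section $f$ with compact support in $B_3 \setminus (\overline B_2 \cup Z_\cone)$. Let $W'$ be the unique solution of $\Delta W' = f$ with $W' \in L^6$ and $dW' \in L^2$. By the Sobolev inequality it is close to $\chi W$.

For small $\rho$ we can regard $f$ as a section of $\ell$ over $(Y, \rho^{-2}g)$. Solve $\Delta w = f$ there. Since \eqref{eqn:sobolev} is scale invariant, $\|w\|_{L^6} + \|dw\|_{L^2}$ is bounded. Hence $w \to W'$.

It remains to find $\dot a$. For small $\rho$, the open set $Y \setminus (\overline B_{3\rho/2} \cup Z)$ is connected and $\ell$ is non-trivial on it. So its top cohomology with compact supports and coefficients in $\ell$ vanishes. We can therefore write $\dv(a\,dw) = -\dv V$, where $V$ is a smooth $\ell$-valued vector density with compact support in this set. As $v$ does not vanish there, $V = \dot a\,v$ for a smooth symmetric $\dot a$ with the same support.
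\end{step}

\begin{step}[A three-ball inequality]
In this step and the next, assume that $\val(x) \geq 3$ and, for a contradiction, that $\nu_4 < \nu$. Fix $\gamma \in (\nu_4,\nu)$ different from all $\nu_j$. Let $\cS$ be the set of pairs $(g',x')$ such that $u_{g'}$ has valence at least three and order $\nu$ at $x'$.

Take two such pairs near $(g,x)$. Let $U$ and $U'$ be the corresponding maps into $T_x$, translated so that the marked points are at the origin, and let $A$ and $A'$ be their coefficients. Let $h(r)$ be the sum of the norms $\|\cdot\|_r$ of the distances of $U$ and $U'$ from the centre, and put $D(r) = \|U - U'\|_r$. By \eqref{eqn:doubling},
\begin{equation}\label{eqn:upper}
D(r) \leq h(r) \leq Cr^\nu .
\end{equation}
We claim that there is $\theta > 0$ such that, for pairs sufficiently near $(g,x)$ and for $r \leq \theta$, the conditions
\begin{equation}\label{eqn:threeball}
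D(r/2) \geq 2^{-\gamma}D(r), \qquad h(r)\sup_{B_r}|A-A'| \leq \theta D(r)
\end{equation}
imply that $D(r/4) \geq 2^{-\gamma}D(r/2)$.

Take counterexamples with $\theta \to 0$ and with both pairs converging to $(g,x)$. Rescale so that $r = 1$ and $h(r) = 1$. By Proposition \ref{prop:cone}, the two maps subconverge to $t\cone$ and $(1-t)\cone$ for some $t \in [0,1]$. If $t \neq 1/2$, then $D(1/2)/D(1) \to 2^{-\nu}$, contrary to \eqref{eqn:threeball}.

If $t = 1/2$, apply Proposition \ref{prop:linear} with $\epsilon_i = D(1)$ and $\dot a = 0$. We obtain a harmonic section $w$ of $\ell_P$ over $B_1$. The function
\[ I(r) = r^{-2\gamma}\|w\|_r^2 = \sum_j c_j^2\, r^{2(\nu_j-\gamma)} \]
satisfies $I(1) \leq 1 \leq I(1/2)$ and $I(1/4) \leq I(1/2)$. But $I$ is a strictly convex function of $\log r$. This proves the claim.
\end{step}

\begin{step}[Zeroes of valence at least three]
Every non-zero combination $W$ of the four sections $r^{\nu_j}f_j$, $j \leq 4$, satisfies $\|W\|_{1/2} > 2^{-\gamma}\|W\|_1$. By Step 2 we can fix $\rho \leq \theta$ and $\dot a_1,\dots,\dot a_4$, vanishing on $B_{3\rho/2}$, such that the Jacobi field $w_\sigma$ of $\sum \sigma_j\dot a_j$ satisfies
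\begin{equation}\label{eqn:slow}
\|w_\sigma\|_{\rho/2} > 2^{-\gamma}\|w_\sigma\|_\rho \qquad \text{for all } \sigma \in \R^4 \setminus\{0\}.
\end{equation}
For small $s \in \R^4$, let $g_s$ be the metric with coefficients $a + \sum s_j\dot a_j$. We claim that
\begin{equation}\label{eqn:lipschitz}
|s-s'| \leq C|y-y'|
\end{equation}
whenever $(g_s,y)$ and $(g_{s'},y')$ belong to $\cS$ and are sufficiently near $(g,x)$.

If not, there are sequences of such pairs converging to $(g,x)$, with $\epsilon_i = |s_i'-s_i| > 0$, $|y_i'-y_i| = o(\epsilon_i)$, and $(s_i'-s_i)/\epsilon_i \to \sigma \neq 0$. By Proposition \ref{prop:metric} and the uniform Lipschitz bound, $|U_i'-U_i|/\epsilon_i \to |w_\sigma|$ in $L^2(B_\rho)$. All the metrics agree with $g$ on $B_{3\rho/2}$, so $\sup_{B_\rho}|A_i-A_i'| = o(\epsilon_i)$.

Fix a large $i$. By \eqref{eqn:slow}, we have $D(\rho) \geq c\epsilon_i$ and $D(\rho/2) \geq 2^{-\gamma}D(\rho)$. We apply Step 3 successively at the radii $r = 2^{-k}\rho$. At each stage $D(r) \geq c\epsilon_i(r/\rho)^\gamma$, so the second condition in \eqref{eqn:threeball} follows from \eqref{eqn:upper}, uniformly in $k$. Hence this lower bound holds for all $k$. Since $\gamma < \nu$, it contradicts \eqref{eqn:upper}, and \eqref{eqn:lipschitz} is proved.

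By \eqref{eqn:lipschitz}, the small $s$ for which $(g_s,y) \in \cS$ for some $y$ near $x$ lie in a Lipschitz image of a subset of $\R^3$. So they form a null set in $\R^4$. But by Step 1 they include all sufficiently small $s$. This contradiction shows that $\cone$ is stable.
\end{step}

\begin{step}[Zeroes of valence two]
Suppose that $x$ is degenerate. Apply Step 2 to the three linear functions. We obtain a family $g_s$, $s \in \R^3$, equal to $g$ near $x$, such that $\sigma \mapsto dw_\sigma(x)$ is invertible. By Lemma \ref{lem:cleanup}, the maps $u_s = u_{g_s}$ are ordinary harmonic functions on a fixed ball about $x$. On a smaller ball the convergence in Proposition \ref{prop:metric} is therefore smooth.

Consequently $|du_s(y) - du_{s'}(y)| \geq c|s-s'|$ for small $s, s'$ and $y$ near $x$. If $du_s(y) = 0$ and $du_{s'}(y') = 0$, it follows that
\[ c|s-s'| \leq |du_s(y')| \leq |\nabla^2u_s(y)(y'-y)| + C|y'-y|^2 . \]
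So on the set of such zeroes $s$ is a Lipschitz function of $y$. At a degenerate zero, its approximate differential, if it exists, vanishes on the kernel of the Hessian. By the area formula, the small $s$ for which there is a degenerate zero near $x$ form a null set in $\R^3$. This again contradicts Step 1. Hence $g \in \cR$. \qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trivalent}]
A trivalent tree admits no points of type (3). The points of type (1) are isolated in $Z$, and those of type (2) form an open subset of $Z$. So both sets are compact. The first is finite, and the second is a closed smooth curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauge}]
The singular set of the sequence is the zero set of the uniform limit of $|\Phi_i|/\|\Phi_i\|_{L^2}$, or of $|\Psi_i|/\|\Psi_i\|_{L^2}$ \cite{taubes1, hw, wz}. For real representations these two functions coincide. By \cite[Theorem 1.1]{hwz}, convergence of $\rho_i$ to $T$ in the Morgan--Shalen compactification implies that the limiting $\Z_2$ harmonic one-form is a constant multiple of $du_g$. So the singular set is $Z$.
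\end{proof}

\begin{rem}\label{rem:example}
The following example shows that $\cR$ may contain metrics with points of type (3). Let $q_1,\dots,q_4$ be the vertices of a regular tetrahedron in the equator of $S^3$. Their four Voronoi cells meet at the poles. Remove equal small balls about the $q_j$ and double the result. This gives $Y = \#^3(S^1 \times S^2)$, on which we choose a metric $g_0$ invariant under all the symmetries.

Consider the graph with two vertices joined by four unit edges. Map the $j$-th doubled cell to the $j$-th edge by the harmonic function with boundary values $0$ and $1$, and lift this to a map $u_0$ of the universal covers. By the reflection principle, $u_0$ is locally a harmonic function into a segment away from the edges of the cells. These have capacity zero, so the first variation in \eqref{eqn:variation} towards a minimiser is non-negative for $\eta = 1$. By convexity $u_0$ is harmonic. Its monodromy about the edges is $-1$, so $g_0 \in \cM$.

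Take a small symmetric simplex about a pole, with its $j$-th vertex in the $j$-th cell. For $g$ near $g_0$, let $F_j$ be the closure of the set which $u_g$ maps into the $j$-th open leg. The sets $F_j$ cover the simplex. By Lemma \ref{lem:cleanup}, $F_j$ misses the face opposite to the $j$-th vertex. The Knaster--Kuratowski--Mazurkiewicz lemma gives a point common to all four, and this point has valence four. If $g \in \cR$, it is of type (3).
\end{rem}

\end{document}
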